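\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddc}{dd^c}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmax}{\widetilde{\max}}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Finite-time limits of the K\"ahler--Ricci flow]
{Gromov--Hausdorff limits of the K\"ahler--Ricci flow at finite-time singularities}
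\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the diameter of a compact K\"ahler--Ricci flow stays bounded up to
any finite-time singularity. When the limiting class is semiample, as it is on
every projective manifold, we prove that the flow converges in the
Gromov--Hausdorff sense to a metric space homeomorphic to the target of the
associated contraction, as conjectured by Song and Tian. The volume may collapse,
and no curvature bound or symmetry is assumed. The proof combines logarithmically
rescaled Skoda inequalities with auxiliary Monge--Amp\`ere equations, a strategy
used by J.~Cao to estimate small eigenvalues on K\"ahler degenerations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of complex dimension
$n$, and let $\omega(t)$ be the solution of the K\"ahler--Ricci flow
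\[
\partial_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,
\]
on its maximal interval $[0,T)$. We assume throughout that $T<\infty$. We write
$d_t$ for the distance of $\omega(t)$, $B_t(x,\rho)$ for its open balls, and
$\mu_t=\omega(t)^n/\int_X\omega(t)^n$ for its normalized volume form. This paper
is about the behavior of the metric spaces $(X,d_t)$ as $t\to T$.

The limiting class $[\omega_0]-2\pi T c_1(X)$ is nef and not K\"ahler \cite{TZ}.
It is called \emph{semiample} if there are a normal compact K\"ahler space
$(Y,\omega_Y)$ and a surjective holomorphic map with connected fibers
\begin{equation}\label{eq:semiample}
f\colon X\to Y\qquad\text{such that}\qquad
[\omega_0]-2\pi Tc_1(X)=[f^*\omega_Y].
\end{equation}
If $X$ is projective, this condition is automatic. For rational classes it is
Kawamata's base point free theorem, and for arbitrary K\"ahler classes it is a
theorem of Das and Hacon \cite{DH}. Divisorial contractions, flipping
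contractions and Mori fiber spaces all occur as $f$. The volume of $\omega(t)$
tends to zero exactly when $\dim Y<n$.

The analytic minimal model program of Song and Tian predicts that the flow
carries out the contraction $f$ at the level of metric spaces. Its first step is
the following.

\begin{conjecture}[\cite{Tian08,ST}; see also \cite{Tos}]\label{conj}
The diameter of $(X,d_t)$ is bounded on $[0,T)$. Under \eqref{eq:semiample}, the
spaces $(X,d_t)$ converge in the Gromov--Hausdorff sense, as $t\to T$, to a
compact metric space homeomorphic to $Y$.
\end{conjecture}

Our first result bounds the size of balls from below. It does not require
semiampleness.

\begin{theorem}\label{thm:A}
Let $\eps>0$ and $q=20n(n+1)$. There is a constant $c>0$ such that
\[
\mu_t\bigl(B_t(x,\rho)\bigr)\ge c\rho^{2n+\eps}
\qquad\text{and}\qquad
\int_{B_t(x,\rho)}\omega_0^n\ge c\rho^{q}
\]
for all $t\in[0,T)$, $x\in X$ and $0<\rho\le1$. In particular,
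$\sup_{t<T}\diam(X,d_t)<\infty$.
\end{theorem}

The second result compares $d_t$ with the length distance $d_Y$ of $\omega_Y$.
Put
\[
\varpi(r)=\bigl(\log\log(e^e+r^{-1})\bigr)^{-1/2}\quad(r>0),\qquad \varpi(0)=0.
\]

\begin{theorem}\label{thm:B}
Assume \eqref{eq:semiample}. There is a constant $C>0$ such that, for all
$t\in[0,T)$ and $x,x'\in X$, with $r=d_Y(f(x),f(x'))$,
\[
C^{-1}r\le d_t(x,x')\le
C\varpi(r)+C\Bigl(\log\bigl(2+\tfrac1{T-t}\bigr)\Bigr)^{-1/2}.
\]
In particular, the $d_t$-diameters of all fibers of $f$, including the singular
ones, tend to zero uniformly.
\end{theorem}

Theorem~\ref{thm:B} determines the topology of every subsequential limit. A heat
flow argument then shows that all these limits coincide, which completes the
proof of Conjecture~\ref{conj}.

\begin{theorem}[Main theorem]\label{thm:main}
Assume \eqref{eq:semiample}. There is a length metric $d_T$ on $Y$, inducing the
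analytic topology, such that
\[
\sup_{x,x'\in X}\bigl|d_t(x,x')-d_T(f(x),f(x'))\bigr|\longrightarrow0
\qquad\text{as }t\to T.
\]
Consequently $(X,d_t)$ converges to $(Y,d_T)$ in the Gromov--Hausdorff sense.
\end{theorem}

\begin{remark}
When $Y$ is a point, these results go back to Perelman's estimates \cite{SeT}.
Song and Weinkove \cite{SW1,SW2} proved convergence when $f$ blows down disjoint
exceptional divisors to smooth points or to certain orbifold points. Song,
Sz\'ekelyhidi and Weinkove \cite{SSW} obtained subsequential convergence for
projective bundles, and Song and Yuan \cite{SY} treated flips with Calabi
symmetry. Jian, Song and Tian \cite{JST} extended Perelman's estimates to
finite-time singularities and obtained sharp fiber estimates for Fano bundles.
Theorem~\ref{thm:main} places no restriction on $f$ or on the singularities of
$Y$. Its infinite-time counterpart, for semiample $K_X$, is a recent theorem of
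Lee, Tosatti and Zhang \cite{LTZ}.
\end{remark}

\begin{remark}
When the volume does not collapse, Theorem~\ref{thm:A} is essentially due to Guo,
Phong, Song and Sturm \cite{GPSS}; see also \cite{GPSS2,GT,Vu}. Their general
theorem requires an entropy bound for $\mu_t$ with respect to a fixed volume
form. This bound can fail for collapsing flows. For example, along a shrinking
soliton that is not Einstein, $\mu_t$ concentrates on a proper subvariety.
\end{remark}

\begin{remark}
Upper bounds for distances of the type in Theorem~\ref{thm:B} have been derived
from a modulus of continuity of the K\"ahler potential \cite{Li21,GGZ}, and from
lower Ricci bounds \cite{GSS}. We use neither of these.
\end{remark}

\begin{remark}
When $\dim Y=n$, the flow converges smoothly to a K\"ahler metric on a Zariski
open subset of $Y$. We show in Corollary~\ref{cor:completion} that the completion
of this metric is also homeomorphic to $Y$, and that it is isometric to $(Y,d_T)$
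if the exceptional locus has finite image. We do not prove this isometry in
general.
\end{remark}

Let us outline the proofs. The guiding idea comes from Cao's lower bound for
small eigenvalues on K\"ahler degenerations \cite{Cao}, which builds on the
uniform Skoda inequality of Li \cite{Li24} and on the auxiliary Monge--Amp\`ere
equations of \cite{GPSS,GT}. Two features of that argument matter here. The
auxiliary equations need nothing more than a Skoda inequality for the measure at
hand. And a Skoda inequality that degenerates can be made uniform by dividing the
K\"ahler class by a logarithm, at only a logarithmic cost in the estimates.

For Theorem~\ref{thm:A} we use the first feature. We show that $\mu_t$ satisfies
a uniform Skoda inequality for $\omega(t)$-plurisubharmonic functions, even when
its entropy is unbounded. The main step is a stability estimate, which we obtain
by solving a Monge--Amp\`ere equation at a slightly earlier time and then running
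the flow forward.

For Theorem~\ref{thm:B} we use the second feature, with a small ball in place of
the degenerating fiber. By Theorem~\ref{thm:A}, the normalized background volume
of a ball of radius $e^{-L}$ satisfies a uniform Skoda inequality in a fixed
class divided by $L$. We can therefore place a definite Monge--Amp\`ere mass on
the ball with a potential of size $O(L)$. On the other hand, boundedness of the
flow potential forces a Lelong-type mass of $\omega(t)$ near a fiber to be
$o(1/L)$ for a suitable $L$. The logarithms cancel, and it follows that a
neighborhood of the fiber is covered by a bounded number of small balls. Since
this neighborhood is connected, it has small diameter.

Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:volume}
and~\ref{sec:distance}. In Section~\ref{sec:convergence} we deduce
Theorem~\ref{thm:main}. Section~\ref{sec:birational} treats bimeromorphic
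contractions, and Section~\ref{sec:questions} describes what remains of the
Song--Tian picture.

\subsection*{Notation and conventions}
We normalize $d^c$ so that $\ddc=\sqrt{-1}\partial\bar\partial$. For a K\"ahler
form $\omega$ and a function $u$ we write
\[
\omega_u=\omega+\ddc u,\qquad \Delta_\omega u=\tr_\omega\ddc u,\qquad
|du|_\omega^2=\tr_\omega(du\wedge d^cu).
\]
Lengths are normalized so that $u$ is $1$-Lipschitz exactly when
$du\wedge d^cu\le\omega$ almost everywhere. The set of $\omega$-plurisubharmonic
($\omega$-psh) functions is $\PSH(X,\omega)$. Positive constants $c,C$ may change
from line to line, and never depend on $t$.

A K\"ahler form on a complex space is locally $\ddc$ of the restriction of a
smooth strictly plurisubharmonic function under a local embedding. Its length
distance induces the analytic topology. Smooth functions on a complex space are
also defined through local embeddings.

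We fix a regularized maximum $\rmax\colon\R^2\to\R$. It is smooth, convex and
nondecreasing in each variable, it commutes with adding a constant to both
variables, and $\rmax(a,b)=\max(a,b)$ when $|a-b|\ge1$. The regularized maximum
of two $\omega$-psh functions is $\omega$-psh.

After a parabolic rescaling, we assume from now on that $T=1$.

\section{Volume lower bound}\label{sec:volume}

In this section we prove Theorem~\ref{thm:A}. Section~\ref{sec:aux} explains how
a Skoda inequality controls the volume of balls. Section~\ref{sec:skoda}
establishes such an inequality along the flow, and Section~\ref{sec:proofA}
concludes.

\subsection{Auxiliary Monge--Amp\`ere equations}\label{sec:aux}

Let $\omega$ be a K\"ahler form on $X$, and let $\nu$ be a smooth positive volume
form of mass one. We say that $(\omega,\nu)$ \emph{satisfies the Skoda inequality
with constants} $\alpha,A>0$ if
\[
\int_Xe^{-\alpha p}\,d\nu\le A
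\qquad\text{for all }p\in\PSH(X,\omega)\text{ with }\sup_Xp=0.
\]
By Demailly's regularization theorem, it is enough to test smooth $p$. Each fixed
pair satisfies this inequality with some constants \cite{Tian87}. We use the
following form of Ko\l odziej's estimate.

\begin{theorem}[{\cite{Yau}, \cite[Theorem A]{DGG}}]\label{thm:DGG}
Suppose that $(\omega,\nu)$ satisfies the Skoda inequality with constants
$\alpha,A$. Let $\sigma>1$, and let $F>0$ be smooth, with $\int_XF\,d\nu=1$ and
$\|F\|_{L^\sigma(\nu)}\le2$. Then there is a smooth $\omega$-psh function $h$
with
\[
\omega_h^n=\Bigl(\int_X\omega^n\Bigr)F\nu,\qquad
-C(n,\sigma,\alpha,A)\le h\le0.
\]
\end{theorem}

The next lemma is a variant of results in \cite{GPSS,GT}. We include a short
proof.

\begin{lemma}\label{lem:FK}
Let $\mu=\omega^n/\int_X\omega^n$, and suppose that $(\omega,\mu)$ satisfies the
Skoda inequality with constants $\alpha,A$. Let $0<\gamma<1/n$. Then every
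Lipschitz function $u$ satisfies
\begin{equation}\label{eq:FK}
\int_Xu^2\,d\mu\le C\mu(\supp u)^\gamma\int_X\bigl(|du|^2_\omega+u^2\bigr)\,d\mu,
\end{equation}
and every ball of radius $\rho\le1$ has $\mu$-measure at least
$c\rho^{2/\gamma}$. The constants depend only on $n,\gamma,\alpha,A$.
\end{lemma}

\begin{proof}
Put $v=2\mu(\supp u)$. We may assume $0<v<1$. Choose a smooth function
$0\le G\le1$ with $G=1$ on $\supp u$ and $\mu(G>0)\le v$. Let
$\sigma=1/(n\gamma)>1$ and $F=v^{-1/\sigma}G+b$, where the constant $b\in(0,1]$
makes $\int_XF\,d\mu=1$. Then $\|F\|_{L^\sigma(\mu)}\le2$. Let $h$ be given by
Theorem~\ref{thm:DGG}. By the arithmetic-geometric mean inequality,
\[
\Delta_\omega h\ge n(F^{1/n}-1)\ge n(v^{-\gamma}-1)\qquad\text{on }\supp u.
\]
The function $H=1-h$ takes values in $[1,C]$. Integration by parts gives
\[
\frac{n(v^{-\gamma}-1)}{C}\int_Xu^2\,d\mu
\le\int_X\frac{u^2}{H}(-\Delta_\omega H)\,d\mu
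=\int_X\Bigl(|du|_\omega^2-\Bigl|du-\frac uH\,dH\Bigr|_\omega^2\Bigr)d\mu,
\]
and \eqref{eq:FK} follows.

For the last assertion we use the standard iteration of Akutagawa and Carron.
Applying \eqref{eq:FK} to $u=(\rho/2-d(x,\cdot))_+$, we get
\[
\rho^2\mu(B(x,\rho/4))\le C\mu(B(x,\rho))^{1+\gamma}.
\]
Hence, for a suitable uniform constant $C'$, the quantity
$a(\rho)=C'\rho^{-2/\gamma}\mu(B(x,\rho))$ satisfies
$a(\rho/4)\le a(\rho)^{1+\gamma}$. If $a(\rho)<1$, then $a(4^{-j}\rho)$ decays
doubly exponentially in $j$. This is impossible, because the metric is smooth at
$x$. So $a(\rho)\ge1$.
\end{proof}

We also need to compare two Monge--Amp\`ere measures against a test function. Let
$h,h'$ be smooth $\omega$-psh functions and let $u\in W^{1,2}(X)$. Put
$S=\sum_{j=0}^{n-1}\omega_h^j\wedge\omega_{h'}^{n-1-j}$, so that
$\omega_h^n-\omega_{h'}^n=\ddc(h-h')\wedge S$. Integration by parts and the
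Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\Bigl|\int_Xu\,(\omega_h^n-\omega_{h'}^n)\Bigr|^2
\le\int_{\supp(h-h')}du\wedge d^cu\wedge S\;\cdot
\int_X(h'-h)(\omega_h^n-\omega_{h'}^n).
\end{equation}
We apply this when $du\wedge d^cu$ is dominated by a closed positive current.
Such functions form the complex Sobolev space of Dinh and Sibony \cite{DS}, and
distance functions were studied from this point of view in \cite{Li21,Vu}.

\subsection{A uniform Skoda estimate along the flow}\label{sec:skoda}

The aim of this subsection is the following estimate.

\begin{proposition}\label{prop:skoda}
The pairs $(\omega(t),\mu_t)$, $\frac12\le t<1$, satisfy the Skoda inequality
with constants independent of $t$.
\end{proposition}

Fix a smooth positive volume form $\Omega$ of mass one, and put
\[
\theta_t=\omega_0+t\,\ddc\log\Omega,\qquad V_t=\int_X\omega(t)^n.
\]
The forms $\theta_t$ need not be positive, but $\theta_t\le C\omega_0$. We have
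$\omega(t)=\theta_t+\ddc\vphi(t)$, where
\[
\dot\vphi=\log\frac{\omega(t)^n}{\Omega},\qquad\vphi(0)=0.
\]
We write $\Delta$ for the Laplacian of the evolving metric, and recall some
standard estimates \cite{TZ}. The maximum principle gives $\vphi\le C$. The
identity
\[
(\partial_t-\Delta)(t\dot\vphi-\vphi-nt)=-\tr_{\omega(t)}\omega_0
\]
gives $t\dot\vphi\le\vphi+nt$, which means that $\vphi/t-n\log t$ is
nonincreasing. Therefore
\begin{equation}\label{eq:basic}
\vphi\le C,\qquad\dot\vphi\le C,\qquad
\frac st\vphi(t)-\vphi(s)\le n(t-s)\quad(0<s<t<1).
\end{equation}
Since $\theta_t$ is affine in $t$, we also have
\begin{equation}\label{eq:affine}
\theta_s=\frac st\theta_t+\Bigl(1-\frac st\Bigr)\omega_0,
\qquad\text{and hence}\qquad V_s\ge(t-s)^nV_0.
\end{equation}

\begin{lemma}\label{lem:forward}
Let $0<t<1$, and let $w$ be a smooth function with $\theta_t+\ddc w\ge0$ and
$w\le At$ for some $A\ge0$. Put $D(s)=\frac stw-\vphi(s)$ for $0\le s\le t$. Then
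$D(s)$ is $\omega(s)$-psh, and
\[
\max_X\,(w-\vphi(t))\le\max_XD(t-r)+(A+C)r+nr|\log r|\qquad(0<r\le t).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:affine}, we have $\omega(s)+\ddc D(s)\ge(t-s)\omega_0$. For $s<t$,
take the trace with respect to $\omega(s)$, and apply $\lambda\ge1+\log\lambda$
to each eigenvalue of $(t-s)\omega_0$. This gives
\[
\Delta D\ge\log\frac{(t-s)^n\omega_0^n}{\omega(s)^n}
\ge n\log(t-s)-C-\dot\vphi(s).
\]
Since $\partial_sD=w/t-\dot\vphi(s)$, we obtain
$(\partial_s-\Delta)D\le A+C-n\log(t-s)$. Now apply the maximum principle on
$[t-r,t)$.
\end{proof}

\begin{lemma}\label{lem:skodaOmega}
The pairs $(\omega(t),\Omega)$, $0<t<1$, satisfy the Skoda inequality with
constants independent of $t$.
\end{lemma}

\begin{proof}
Let $p$ be smooth and $\omega(t)$-psh, with $\max p=0$. Put
$b=\max(p+\vphi(t))$ and $w=p+\vphi(t)-b$. Lemma~\ref{lem:forward}, with $A=0$
and $r=t$, gives $p-b\le C$. So $b\ge-C$, and then $p\ge w-C$ by
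\eqref{eq:basic}. Since $w$ is $C\omega_0$-psh and $\max w=0$, the claim follows
from the Skoda inequality for the fixed pair $(C\omega_0,\Omega)$.
\end{proof}

The next lemma is a stability estimate in the spirit of \cite{Kol}. The usual
proof would need a bound on the density of $\mu_t$. We avoid this by going back
to time $t-r$, where the density is at most $Cr^{-n}$.

\begin{lemma}\label{lem:stability}
Let $\frac12\le t<1$, and let $p\le1$ be smooth and $\omega(t)$-psh. Then
\[
\max_Xp\le C\,\Omega(\{p>0\})^{1/(5n)}.
\]
\end{lemma}

\begin{proof}
Put $U=\{p>0\}$ and $r=\Omega(U)^{1/(4n)}$. We may assume $0<r\le r_0$, where
$r_0\le1/4$ is a small uniform constant. Let $w=\vphi(t)+p$ and $s=t-r$, and let
$D=D(s)$ be as in Lemma~\ref{lem:forward}. By \eqref{eq:basic}, we have
$w\le Ct$ on $X$ and $D\le nr$ on $X\setminus U$. So the compact set
$K=\{D\ge2nr\}$ is contained in $U$.

Choose a smooth function $0\le G\le1$, supported in $U$ and equal to $1$ on $K$.
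Let $F=r^{-2n}G+b$, where the constant $b\in[1-r^{2n},1]$ makes
$\int_XF\Omega=1$. Then $\|F\|_{L^2(\Omega)}\le2$. By
Lemma~\ref{lem:skodaOmega} and Theorem~\ref{thm:DGG}, there is a smooth
$\omega(s)$-psh function $h$ with
\[
(\omega(s)+\ddc h)^n=V_sF\Omega,\qquad-C\le h\le0.
\]
We have $V_s\ge cr^n$ by \eqref{eq:affine}, and $\omega(s)^n\le C\Omega$ by
\eqref{eq:basic}. Hence $(\omega(s)+\ddc h)^n\ge cr^{-n}\omega(s)^n$ on $K$. If
$r_0$ is small enough, the arithmetic-geometric mean inequality gives
\[
\Delta_{\omega(s)}h\ge c_1/r\qquad\text{on }K,
\]
for a uniform $c_1>0$. Since $\Delta_{\omega(s)}D\ge-n$, the function
$D+(2nr/c_1)h$ has positive Laplacian on $K$. Its maximum is therefore attained
outside $K$, and so $D\le Cr$ on $X$.

Lemma~\ref{lem:forward} now gives $\max p\le Cr|\log r|\le Cr^{4/5}$.
\end{proof}

We turn this into a comparison between $\mu_t$ and $\Omega$.

\begin{lemma}\label{lem:compare}
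Let $\frac12\le t<1$ and $A\ge1$. Let $u\colon X\to[0,1]$ be Lipschitz. Suppose
that $du\wedge d^cu\le A\omega'$ almost everywhere, for some smooth closed
semipositive form $\omega'$ cohomologous to $\omega(t)$. Then
\[
\int_Xu\,d\mu_t\le C\sqrt A\;\Omega(\supp u)^{1/(10n)}.
\]
\end{lemma}

\begin{proof}
Write $\omega=\omega(t)$, and assume $u\not\equiv0$. Choose a smooth function
$0\le G\le1$ with $G=1$ on $\supp u$ and $\Omega(G>0)\le2\Omega(\supp u)$.
Following Berman's approximation of envelopes \cite{Ber}, we use the Aubin--Yau
theorem to solve
\[
\omega_{p_k}^n=e^{k(p_k-G)}\omega^n,\qquad\omega_{p_k}>0,\qquad k\ge1.
\]
At a minimum of $p_k$ we have $p_k\ge G\ge0$. At a maximum of $p_k-G$ we have
$e^{k(p_k-G)}\le\omega_G^n/\omega^n$. Thus
\[
0\le p_k\le G+\eps_k,
\]
where $\eps_k\ge0$ and $\eps_k\to0$ as $k\to\infty$, with $t$ and $G$ fixed.
Lemma~\ref{lem:stability}, applied to $p_k-\eps_k$, gives
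\[
p_k\le\eta+\eps_k,\qquad\eta=C\,\Omega(\supp u)^{1/(5n)}.
\]

We may assume $\eta\le1/4$, since otherwise the lemma is trivial. For large $k$
we then have $\omega_{p_k}^n\le e^{-k/2}\omega^n$ on $\supp u$. Apply
\eqref{eq:CS} with $h=0$ and $h'=p_k$. The first factor on the right is at most
$A\int_X\omega'\wedge S=nAV_t$, and the second is at most $(\eta+\eps_k)V_t$.
Therefore
\[
(1-e^{-k/2})\int_Xu\,\omega^n\le\int_Xu\,(\omega^n-\omega_{p_k}^n)
\le V_t\sqrt{nA(\eta+\eps_k)}.
\]
Divide by $V_t$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:skoda}]
Write $\omega=\omega(t)$. Let $p$ be smooth and $\omega$-psh with $\max p=0$, and
let $\lambda\ge0$. The function $u=\min\{1,(-p-\lambda)_+\}$ equals $1$ on
$\{p\le-\lambda-1\}$ and is supported in $\{p\le-\lambda\}$.

Let $\kappa(x)=\log(1+e^x)$. Then $0<\kappa'<1$ and $\kappa''>0$, and
$\kappa''\ge1/6$ on $[-1,0]$. Hence
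\begin{equation}\label{eq:convex}
\omega+\ddc\kappa(p+\lambda)
=(1-\kappa')\omega+\kappa'\omega_p+\kappa''\,dp\wedge d^cp
\ge\tfrac16\,du\wedge d^cu.
\end{equation}
Lemmas~\ref{lem:compare} and~\ref{lem:skodaOmega} give
\[
\mu_t(p\le-\lambda-1)\le C\,\Omega(p\le-\lambda)^{1/(10n)}\le Ce^{-c\lambda}.
\]
Integrating in $\lambda$, we obtain $\int_Xe^{-cp/2}\,d\mu_t\le C$.
\end{proof}

\subsection{Proof of the volume lower bound}\label{sec:proofA}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $t\le\frac12$ the metrics $\omega(t)$ are uniformly equivalent, so we assume
$t\ge\frac12$. The first inequality follows from Proposition~\ref{prop:skoda} and
Lemma~\ref{lem:FK}, with $2/\gamma=2n+\eps$. It bounds the number of disjoint
unit balls in $(X,d_t)$, and hence the diameter.

For the second inequality, let $u=\min\{1,(2-3d_t(x,\cdot)/\rho)_+\}$. This
function equals $1$ on $B_t(x,\rho/3)$, is supported in $B_t(x,\rho)$, and
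satisfies $du\wedge d^cu\le9\rho^{-2}\omega(t)$. By the first inequality with
$\eps=1$ and by Lemma~\ref{lem:compare},
\[
c\rho^{2n+1}\le\int_Xu\,d\mu_t\le C\rho^{-1}\,\Omega(B_t(x,\rho))^{1/(10n)}.
\]
So $\Omega(B_t(x,\rho))\ge c\rho^{20n(n+1)}$. Since $\Omega$ is comparable to
$\omega_0^n$, the proof is complete.
\end{proof}

\section{Distance upper bound}\label{sec:distance}

From now on we assume \eqref{eq:semiample} and write $\chi=f^*\omega_Y$. If $Y$
is a point, then Theorems~\ref{thm:B} and~\ref{thm:main} follow from Perelman's
bound $\diam(X,d_t)\le C\sqrt{1-t}$ \cite{SeT}. So we assume $\dim Y\ge1$. By the
$\partial\bar\partial$-lemma, we can choose $\Omega$ so that
\[
\theta_t=(1-t)\omega_0+t\chi.
\]

The main result of this section concerns a single metric and does not involve the
flow. We allow the metric to be singular along an analytic set, for use in
Section~\ref{sec:birational}.

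\begin{theorem}\label{thm:static}
Let $X^\circ\subset X$ be the complement of a proper, possibly empty, analytic
subset. Let $\omega$ be a closed positive $(1,1)$-current on $X$ that is a smooth
K\"ahler form on $X^\circ$. Denote by $d$ its length distance on $X^\circ$, and
by $B(x,\rho)$ the corresponding balls. Suppose that, for some
$\Lambda,q\ge1$ and $\tau\in[0,1]$,
\begin{enumerate}
\item[(a)] $\omega=\chi+\tau(\omega_0-\chi)+\ddc\psi$ with $|\psi|\le\Lambda$;
\item[(b)] $\omega\ge\Lambda^{-1}\chi$ on $X^\circ$;
\item[(c)] $\Omega(B(x,\rho))\ge\Lambda^{-1}\rho^q$ for all $x\in X^\circ$ and
$0<\rho\le1$.
\end{enumerate}
Then there are constants $M_0,C$, depending only on $\Lambda$, $q$ and the fixed
data $f,\omega_0,\omega_Y,\Omega$, such that
\[
\diam_d\bigl\{x\in X^\circ: d_Y(f(x),y)<e^{-6M}\bigr\}\le\frac{C}{\sqrt{\log M}}
\]
for all $y\in Y$ and all $M\ge M_0$ with $\tau M\le1$.
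\end{theorem}

We first deduce Theorem~\ref{thm:B}. The rest of the section is devoted to the
proof of Theorem~\ref{thm:static}.

\subsection{Proof of the distance estimate along the flow}

The following estimates are well known; see \cite{TZ,Zh}.

\begin{lemma}\label{lem:schwarz}
We have $|\vphi|\le C$ and $\tr_{\omega(t)}\chi\le C$ on $X\times[0,1)$.
\end{lemma}

\begin{proof}
At a spatial minimum of $\vphi$ we have $\dot\vphi\ge n\log(1-t)-C$. The right
side is integrable, so $\vphi\ge-C$. The upper bound is in \eqref{eq:basic}.

The function $v=(1-t)\dot\vphi+\vphi+nt$ satisfies
$(\partial_t-\Delta)v=\tr_{\omega}\chi\ge0$. It is bounded below by the maximum
principle, and above by \eqref{eq:basic}. Cover $Y$ by finitely many local
embeddings in which $\omega_Y$ extends to a K\"ahler metric of bounded curvature.
The parabolic Chern--Lu inequality is local, so it gives
\[
(\partial_t-\Delta)\log\tr_\omega\chi\le C_0\tr_\omega\chi
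\]
wherever $\tr_\omega\chi>0$. The maximum principle now bounds
$\log\tr_\omega\chi-C_0v$ from above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The lower bound follows from $\omega(t)\ge c\chi$. By Lemma~\ref{lem:schwarz} and
Theorem~\ref{thm:A}, the metric $\omega(t)$ satisfies the hypotheses of
Theorem~\ref{thm:static} with $X^\circ=X$, $\tau=1-t$, and constants
$\Lambda,q$ independent of $t$. Put
\[
M=\min\Bigl\{\frac1{1-t},\ \frac17\log\frac1r\Bigr\}.
\]
If $M\ge M_0$, then Theorem~\ref{thm:static} with $y=f(x)$ gives
$d_t(x,x')\le C(\log M)^{-1/2}$, which implies the upper bound. If $M<M_0$, then
the expression in the upper bound is bounded below by a positive constant, and we
use the diameter bound of Theorem~\ref{thm:A}.
\end{proof}

\subsection{The mass near a fiber}

We begin by constructing a weight with logarithmic poles along a given fiber.
Choose finitely many open sets $U_a\subset Y$ and closed embeddings $F_a$ of
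$U_a$ into the ball of radius $4$ in some $\C^{N_a}$. We require that $\omega_Y$
has a smooth potential on each $U_a$, and that the sets $\{|F_a|<1\}$ cover $Y$.

Given $y\in Y$, choose $a$ with $|F_a(y)|<1$. Define
$r_y=\min\{1,|F_a-F_a(y)|\}$ on $U_a$, and $r_y=1$ elsewhere. Then
$r_y\le Cd_Y(y,\cdot)$. Fix a smooth nondecreasing function $\zeta$ with
$\zeta(x)=x$ for $x\le-2$ and $\zeta(x)=-1$ for $x\ge-1/2$, and put
\[
g=\zeta(\log r_y\circ f).
\]
Then $g\le-1$, and $g$ is smooth away from $f^{-1}(y)$. It is plurisubharmonic
where $g<-2$, and its second derivatives are bounded elsewhere, uniformly in $y$.
So we can fix a multiple $\beta$ of $\omega_0$, independent of $y$, such that $g$
is $\beta$-psh. Let $V_\beta=\int_X\beta^n$. For $N\ge2$, the function
\[
g_N=\rmax(g,-N)
\]
is smooth and $\beta$-psh on $X$, and $-N\le g_N\le-1$.

For $L\ge2$ we define a generalized Lelong mass, in the sense of Demailly, by
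\begin{equation}\label{eq:mass}
m(L)=\int_{\{g<-L\}}\omega\wedge\beta_{h_1}\wedge\dots\wedge\beta_{h_{n-1}}.
\end{equation}
Here the $h_i$ are any smooth $\beta$-psh functions that agree with $g$ in a
neighborhood of $\{g\ge-L\}$. Two choices of $h_i$ differ by a function with
compact support in $\{g<-L\}$. Since $\omega$ is closed, $m(L)$ does not depend
on these choices.

\begin{lemma}\label{lem:scale}
If $M\ge4$ and $\tau M\le1$, then there is $L\in[\sqrt M,M]$ with
\[
L\,m(L)\le\frac{C}{\log M}.
\]
\end{lemma}

\begin{proof}
Put $N=M+2$ and $R=\beta_{g_N}^{n-1}$. For $2\le L\le M$ we may take $h_i=g_N$ in
\eqref{eq:mass}, and we have $\{g<-L\}=\{g_N<-L\}$. Hence
\[
\int_2^Mm(L)\,dL\le\int_X(-g_N)\,\omega\wedge R.
\]

Multiply the potential of $\omega_Y$ on $U_a$ by a cutoff that equals $1$ on
$\{|F_a|\le2\}$, and pull the product back to $X$. We obtain a smooth function
$\varrho$ such that $\chi'=\chi-\ddc\varrho$ vanishes wherever $g_N\ne-1$. Only
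finitely many functions $\varrho$ occur as $y$ varies. By hypothesis (a) and
integration by parts,
\begin{align*}
\int_X(-g_N)\,\omega\wedge R
={}&\int_X\chi'\wedge R+\tau\int_X(-g_N)(\omega_0-\chi)\wedge R\\
&+\int_X(\psi+\varrho)(\beta-\beta_{g_N})\wedge R.
\end{align*}
The positive measures $\beta\wedge R$ and $\beta_{g_N}\wedge R$ both have mass
$V_\beta$. So the three terms are bounded by $C$, $C\tau N$ and $C$,
respectively. Thus $\int_2^Mm(L)\,dL\le C$. The lemma follows, because
$\int_{\sqrt M}^MdL/L=\frac12\log M$.
\end{proof}

\subsection{A rescaled Skoda estimate on small sets}

The next lemma places a definite Monge--Amp\`ere mass on any open set of volume
$e^{-O(L)}$, using a potential of size $L$. As in \cite{Li24,Cao}, the point is
that the Skoda inequality becomes uniform once the class is divided by the
logarithmic parameter $L$.

\begin{lemma}\label{lem:rescaled}
For every $A>0$ there is $c_0>0$ with the following property. If $L\ge1$ and
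$B\subset X$ is open with $\Omega(B)\ge e^{-AL}$, then there is a smooth
$\beta$-psh function $w$ with
\[
-L\le w\le0,\qquad\int_B\beta_w^n\ge2c_0.
\]
\end{lemma}

\begin{proof}
Choose a smooth function $0\le G\le e^{AL}$, supported in $B$, with
$\int_XG\Omega=\frac12$. Put $\nu=(G+\frac12)\Omega$. Let $\alpha_0,A_0$ be Skoda
constants for the fixed pair $(\beta,\Omega)$. If $p\in\PSH(X,\beta/L)$ and
$\sup p=0$, then $Lp$ is $\beta$-psh. H\"older's inequality gives
\[
\int_Xe^{-\alpha_0p}\,d\nu
\le\Bigl(\int_Xe^{-\alpha_0Lp}\,d\nu\Bigr)^{1/L}
\le\bigl(2e^{AL}A_0\bigr)^{1/L}\le2e^AA_0.
\]
So $(\beta/L,\nu)$ satisfies the Skoda inequality with constants independent of
$L$ and $B$.

Apply Theorem~\ref{thm:DGG} to this pair with $F=1$, and multiply the solution by
$L$. We obtain a smooth $\beta$-psh function $v$ with $\beta_v^n=V_\beta\nu$ and
$-C_1L\le v\le0$, where $C_1\ge1$ is independent of $L$ and $B$. Put $w=v/C_1$.
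Then $\beta_w\ge\beta_v/C_1$, so $\int_B\beta_w^n\ge V_\beta/(2C_1^n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}

Put $W=\{x\in X^\circ:d_Y(f(x),y)<e^{-6M}\}$. This set is connected. Indeed,
balls of $d_Y$ are connected and $f$ is proper and surjective with connected
fibers, so the preimage of a ball is a connected open subset of $X$. Removing a
proper analytic subset does not disconnect it.

Let $L\in[\sqrt M,M]$ be given by Lemma~\ref{lem:scale}, and put
\[
\rho=e^{-6L},\qquad h'=g_{3L}.
\]
We will show that a small ball around any point of $W$ carries a definite part of
the measure $\beta_{h'}^n$.

Fix $x\in W$ and let $B=B(x,\rho)$. By (b), we have $r_y\circ f\le Ce^{-6L}$ on
$B$. If $M_0$ is large enough, it follows that
\[
B\subset\{g<-5L\}.
\]
By (c), we have $\Omega(B)\ge e^{-AL}$ with $A=6q+\log\Lambda$. Let $c_0$ and $w$
be given by Lemma~\ref{lem:rescaled}, and set
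\[
h=\rmax(g,\,w-3L).
\]
This is a smooth $\beta$-psh function. Since $-4L\le w-3L\le-3L$, it has the
following properties:
\begin{itemize}
\item $h=w-3L$ on $B$, so that $\int_B\beta_h^n\ge2c_0$;
\item $h=h'=g$ on $\{g>-2L\}$;
\item $0\le h'-h\le L$ on $X$.
\end{itemize}

For $\delta\ge\rho$, define
\[
u=\min\bigl\{1,\,(2-d(x,\cdot)/\delta)_+\bigr\}\qquad\text{on }X^\circ.
\]
Then $u=1$ on $B$, $u=0$ outside $B(x,2\delta)$, and
$du\wedge d^cu\le\delta^{-2}\omega$. In particular, $u$ is bounded and has finite
Dirichlet integral with respect to $\beta$. The set $X\setminus X^\circ$ has real
codimension at least two, so $u\in W^{1,2}(X)$.

Apply \eqref{eq:CS} to the K\"ahler form $\beta$ and the functions $h,h',u$. The
support of $h-h'$ lies in $\{g<-L\}$, and both $h$ and $h'$ are admissible in
\eqref{eq:mass}. So the first factor on the right of \eqref{eq:CS} is at most
$n\delta^{-2}m(L)$. The second is at most $LV_\beta$. Therefore
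\[
\Bigl|\int_Xu\,(\beta_h^n-\beta_{h'}^n)\Bigr|
\le\frac{\sqrt{nV_\beta\,L\,m(L)}}{\delta}.
\]
We now take
\[
\delta=\rho+c_0^{-1}\sqrt{nV_\beta\,L\,m(L)}.
\]
Then $\delta\le C(\log M)^{-1/2}$ by the choice of $L$, and
\begin{equation}\label{eq:definite}
\int_{B(x,2\delta)}\beta_{h'}^n\ge\int_Xu\,\beta_{h'}^n
\ge\int_Xu\,\beta_h^n-c_0\ge c_0.
\end{equation}

Neither $\delta$ nor $h'$ depends on $x$, and $\beta_{h'}^n$ has total mass
$V_\beta$. By \eqref{eq:definite}, a subset of $W$ with mutual distances at least
$4\delta$ has at most $V_\beta/c_0$ points. Taking a maximal such subset, we
cover $W$ by at most $V_\beta/c_0$ open balls of radius $4\delta$. Since $W$ is
connected,
\[
\diam_dW\le\frac{8V_\beta}{c_0}\,\delta\le\frac{C}{\sqrt{\log M}}.
\]
This proves Theorem~\ref{thm:static}.\qed

\section{Applications and discussions}

\subsection{Convergence of the flow}\label{sec:convergence}

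Along a Ricci flow, the heat equation does not increase Lipschitz constants. This
fact underlies the monotonicity results of McCann and Topping \cite{MT} and of
Bamler \cite{Bam}. Together with Theorem~\ref{thm:B}, it shows that distances are
almost nondecreasing near the singular time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functions $d_t$ on $X\times X$ are uniformly bounded. By
Theorem~\ref{thm:B} and the triangle inequality, they have a common modulus of
continuity, up to an error that tends to zero as $t\to1$. The proof of the
Arzel\`a--Ascoli theorem then shows that every sequence of times tending to $1$
has a subsequence along which $d_t$ converges uniformly. By Theorem~\ref{thm:B}
again, the limit is the pullback of a metric $d'$ on $Y$ with
\[
C^{-1}d_Y\le d'\le C\varpi(d_Y).
\]
In particular, $d'$ induces the analytic topology. It is a length metric, because
$(Y,d')$ is a Gromov--Hausdorff limit of compact length spaces.

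It remains to prove that the limit is unique. Let $d'$ and $d''$ be the limits
along $s_j\to1$ and $t_j\to1$. After passing to a subsequence of $(t_j)$, we may
assume $s_j<t_j$. Fix $x,x'\in X$ and $\eps>0$, and put $y=f(x)$, $y'=f(x')$. By
the Stone--Weierstrass theorem, there is a smooth function $\eta$ on $Y$ with
$|\eta-d'(y,\cdot)|\le\eps$. We have
$\pm\ddc(\eta\circ f)\le C_\eta\chi$. So, after enlarging $C_\eta$,
Lemma~\ref{lem:schwarz} gives
\begin{equation}\label{eq:eta}
|\Delta_{\omega(t)}(\eta\circ f)|\le C_\eta\qquad\text{for all }t<1.
\end{equation}

For large $j$ we have $|d_{s_j}(x,\cdot)-\eta\circ f|\le2\eps$. By smoothing the
distance function, we find a smooth function that is $(1+\eps)$-Lipschitz for
$d_{s_j}$ and within $3\eps$ of $\eta\circ f$. Let $u$ solve
$\partial_tu=\Delta u$ on $[s_j,t_j]$ with this initial value. The Bochner
formula along the flow reads
\[
(\partial_t-\Delta)|du|^2_{\omega(t)}
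=-|\nabla\nabla u|^2-|\nabla\overline\nabla u|^2\le0.
\]
So $u(t_j)$ is $(1+\eps)$-Lipschitz for $d_{t_j}$. By \eqref{eq:eta} and the
maximum principle,
\[
|u(t_j)-\eta\circ f|\le3\eps+C_\eta(t_j-s_j).
\]
Evaluating at $x$ and $x'$, we obtain
\[
d'(y,y')\le(1+\eps)\,d_{t_j}(x,x')+8\eps+2C_\eta(t_j-s_j).
\]
Let $j\to\infty$ and then $\eps\to0$. This gives $d'\le d''$. By symmetry,
$d'=d''$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:A}, the space $(Y,d_T)$ contains at most
$C_\eps\rho^{-2n-\eps}$ disjoint balls of radius $\rho\le1$. So its upper
Minkowski dimension is at most $2n$.
\end{remark}

\subsection{Bimeromorphic contractions}\label{sec:birational}

Suppose that $\dim Y=n$. Let $E$ be the exceptional locus of $f$, and identify
$X^\circ=X\setminus E$ with $Y^\circ=Y\setminus f(E)$. By \cite{TZ,CT}, the flow
converges in $C^\infty_{\rm loc}(X^\circ)$ to a K\"ahler metric $\omega_T$. Let
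$d^\circ$ be the length distance of $(Y^\circ,\omega_T)$.

\begin{corollary}\label{cor:completion}
The distance $d^\circ$ extends to a metric on $Y$ that induces the analytic
topology. Thus the metric completion of $(Y^\circ,\omega_T)$ is homeomorphic to
$Y$. We have $d_T\le d^\circ$, and the two metrics agree locally on $Y^\circ$. If
$f(E)$ is finite, then $d_T=d^\circ$.
\end{corollary}

\begin{proof}
The functions $\vphi(t)-Ct$ decrease to a bounded $\chi$-psh function $\psi$, and
$\omega_T=\chi+\ddc\psi$ on $X^\circ$. By Lemma~\ref{lem:schwarz}, this current
satisfies hypotheses (a) and (b) of Theorem~\ref{thm:static} with $\tau=0$.

To verify (c), choose a quasi-psh function $P\le0$ that is smooth on $X^\circ$
and has logarithmic poles along $E$. After scaling, we may assume that $P$ is
$\omega_0$-psh. The cutoffs $\xi_j=\min\{1,(2+P/j)_+\}$ have compact support in
$X^\circ$ and increase to $1$. As in \eqref{eq:convex},
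\[
d\xi_j\wedge d^c\xi_j\le\frac6j\Bigl(\omega_0+\ddc\bigl(j\kappa(1+P/j)\bigr)\Bigr).
\]
Since $V_t$ is bounded below, it follows that
$\int_X|d\xi_j|^2_{\omega(t)}\,d\mu_t\le C/j$, uniformly in $t$.

Let $u$ be a bounded $d^\circ$-Lipschitz function on $X^\circ$. Apply
\eqref{eq:FK} to $\xi_ju$ and $\omega(t)$, let $t\to1$, and then let
$j\to\infty$. This shows that \eqref{eq:FK} holds for $u$ on
$(X^\circ,\omega_T)$. The iteration in Lemma~\ref{lem:FK} now shows that every
$d^\circ$-ball of radius $\rho\le1$ has $\omega_T^n$-volume at least
$c\rho^{2n+1}$. Since $\omega_T^n\le C\Omega$, hypothesis (c) holds.

Theorem~\ref{thm:static} gives $d^\circ\le C\varpi(d_Y)$ whenever $d_Y$ is small,
and (b) gives $d^\circ\ge cd_Y$. As $Y^\circ$ is dense in $Y$, the first two
assertions follow.

Smooth convergence on $X^\circ$ gives $d_T\le d^\circ$. Since $d_t\ge cd_Y$,
minimizing $d_t$-geodesics between points close to a given point of $X^\circ$
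stay in a fixed compact subset of $X^\circ$. So the two metrics agree locally on
$Y^\circ$.

Finally, suppose that $f(E)$ is finite. A minimizing $d_T$-geodesic then meets
$f(E)$ at only finitely many times. Each compact subarc in $Y^\circ$ has the same
length for both metrics. Since $d^\circ$ is continuous on $Y\times Y$, summing
over the subarcs gives $d^\circ\le d_T$.
\end{proof}

\subsection{Remaining questions}\label{sec:questions}

The program of Song and Tian makes further predictions that we have not proved.
One expects $d_T=d^\circ$ for every bimeromorphic contraction. By
Corollary~\ref{cor:completion}, what is missing is to exclude shortcuts along
$f(E)$ when this set has positive dimension. When $\dim Y<n$, we have not shown
that $d_T$ comes from a smooth metric on a Zariski open subset of $Y$. We have
also not considered the weak flow of \cite{ST} after time $T$.

Finally, we do not expect the rates in Theorem~\ref{thm:B} to be sharp. The
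results of \cite{SeT,JST} suggest that the fibers should shrink like
$(T-t)^{1/2}$. Our logarithmic rate comes from Lemma~\ref{lem:scale}, which uses
only that the potential is bounded.

\end{document}
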